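\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Endpoint Strichartz Estimates on Spheres and Zoll Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Huang and Sogge determined the Sobolev regularity needed for $L^q_{t,x}$ Strichartz estimates on Zoll manifolds, up to the endpoint. We prove the endpoint estimate on every Zoll surface for all $2\le q<\infty$, including the critical exponent $q=14/3$. In dimension $d\ge3$ we prove it for $2\le q<2(d+1)/(d-1)$. This completes the list of $L^q_{t,x}$ Strichartz estimates on $S^2$ and $S^3$. The cases that remain when $d\ge4$ are equivalent to Rudin's conjecture on the squares. The proof combines lossless estimates for periodic waves on thin slabs with a superlevel set argument that sums over angular scales.
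\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a Zoll manifold of dimension $d\ge2$, that is, a smooth compact Riemannian manifold whose geodesics are all closed with a common minimal period. The basic example is the round sphere $S^d$. We study the Schr\"odinger equation
\[
i\partial_tu+\Delta u=0,\qquad u(0)=f\in H^s(M),
\]
and ask for which $2\le q<\infty$ and $s\in\R$ its solutions satisfy
\begin{equation}\label{eq:str}
\norm{e^{it\Delta}f}_{L^q([0,1]\times M)}\le C\norm{f}_{H^s(M)}.
\end{equation}
On $S^d$, highest weight harmonics, zonal harmonics and waves focusing at a point show that one needs $s\ge\mu(q)$, where
\[
\mu(q):=\max\Big\{\sigma(q),\ \frac{d-1}2-\frac dq,\ \frac d2-\frac{d+2}q\Big\},\qquad
\sigma(q):=\frac{d-1}{2}\Big(\frac12-\frac1q\Big).
\]
Huang and Sogge \cite{HS} proved \eqref{eq:str} for all $s>\mu(q)$. Our aim is to decide the endpoint $s=\mu(q)$.

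We first state the one-dimensional estimates on which the argument rests. Let $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. For a sequence $b$ supported in $[N,2N]\cap\Z$, put
\[
\E b(x,t):=\sum_nb_ne(nx+n^2t).
\]
Let $1\le D\le N$, let $J$ be an interval of length $1/D$, and give the \emph{slab} $J\times\T$ the probability measure $D\,dx\,dt$. Let $K_q=K_q(N,D)$ be the norm of $\E:\ell^2\to L^q(J\times\T)$, and define $K_{6,\infty}$ likewise with $L^{6,\infty}$. These norms do not depend on the position of $J$.

\begin{theorem}\label{thm:slab}
Write $D=N\theta^2$. The following estimates hold.
\begin{enumerate}
\item[(a)] $K_{6,\infty}\lesssim D^{1/6}$.
\item[(b)] If $\eta>0$ and $D\le N^{1-\eta}$, then $K_4\lesssim_\eta1$. For all $D$, one has $K_4\lesssim_\epsilon D^\epsilon$.
\item[(c)] If $\theta\ge N^{-1/400}$, then $K_{14/3}^{14/3}\lesssim\theta N^{1/3}$.
\end{enumerate}
\end{theorem}

Part (a) is immediate from a theorem of Deng--Fan--Guo--Guo--Luo \cite{DFGGL}. Slabs arise because a wave on $M$ of frequency $N$, whose directions lie within an angle $\theta$, behaves like $\E b$ along geodesic segments of length $1/(N\theta^2)$. Summing over $\theta$ leads to our main result.

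\begin{theorem}\label{thm:main}
Let $M$ be a Zoll manifold of dimension $d$, and let $q_d:=\frac{2(d+1)}{d-1}$. Then \eqref{eq:str} holds with $s=\mu(q)$ in the following cases:
\begin{enumerate}
\item[(i)] $d=2$ and $2\le q<\infty$;
\item[(ii)] $d\ge3$ and $2\le q<q_d$.
\end{enumerate}
In particular, on every Zoll surface,
\[
\norm{e^{it\Delta}f}_{L^{14/3}([0,1]\times M)}\lesssim\norm{f}_{H^{1/7}(M)}.
\]
\end{theorem}

For $d\ge3$ the endpoint estimate is already known when $q>4$, and it fails on $S^d$ when $q=4$. Hence on $S^2$ the estimate \eqref{eq:str} holds if and only if $s\ge\mu(q)$. On $S^3$ it holds if and only if $s\ge\mu(q)$ and $(q,s)\ne(4,\frac14)$. We do not settle the range $d\ge4$, $q_d\le q<4$. We show in Appendix \ref{app} that there the endpoint estimate is equivalent to Rudin's conjecture \cite{Ru} that the squares form a $\Lambda(q)$ set.

\subsection{Context and previous work}
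Burq, G\'erard and Tzvetkov \cite{BGT1} proved Strichartz estimates with loss of derivatives on all compact manifolds. On spheres they obtained \eqref{eq:str} for $q=4$ and $s>\mu(4)$, and they showed that $s=\mu(4)$ is impossible if $d\ge3$. Their bilinear version of this estimate gives well-posedness of the cubic equation in $H^s$, $s>1/4$, on Zoll surfaces \cite{BGT2}. Combining Sogge's eigenfunction bounds with Bourgain's estimate for sums over squares \cite{Bo89} gives the endpoint $s=\mu(q)$ for $q>4$ if $d\ge3$, and for $q\ge6$ if $d=2$; see \cite{BGT4,He}.

Huang and Sogge \cite{HS} reached all $q$, with $s>\mu(q)$, by using bilinear oscillatory integral estimates to relate the problem to Strichartz estimates on the circle. We follow this strategy. On surfaces their exponent changes form at $q=14/3$, where the scale-invariant range begins. At the corresponding exponent on tori \cite{Bo93}, and on $S^d$ with $d\ge3$, a logarithmic loss is unavoidable. Theorem \ref{thm:main} shows that there is no such loss on Zoll surfaces.

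Two recent advances make the endpoint accessible. The first is the uniform weak-type bound of \cite[Theorem 1.1]{DFGGL},
\begin{equation}\label{eq:weak}
\norm{\E b}_{L^{6,\infty}(\T^2)}\lesssim\norm{b}_{\ell^2}.
\end{equation}
The second concerns the $\Lambda(4)$ constant of the first $N$ squares \cite{De,Lew,FM}, whose order Demeter \cite{De} showed to be $(\log N)^{1/4}$. His proof counts the solutions of $n_1^2+n_2^2=n_3^2+n_4^2$ with a logarithmic weight. Lemma \ref{lem:count} is a count of this kind. We prove the version that we need, and the idea should be credited to \cite{De}. The comparison of prime factorizations in its proof goes back to Cilleruelo and C\'ordoba \cite{CC}.

A further logarithm comes from the number of angular scales. On the circle, Skouloudis and Yu \cite{SY} removed such a loss by showing that superlevel sets belonging to distant scales have small intersection. We also use superlevel sets for this purpose, although in our setting the scales separate because they contribute at different amplitudes.

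\subsection{Proof outline}
We write a solution of frequency $N$ as a sum of oscillatory integrals and make a Whitney decomposition in the direction variable, as in \cite{TVV}:
\[
u^2=\sum_{N^{-1/2}\le\theta\lesssim1}B_\theta.
\]
Here $B_\theta$ collects the products of waves that cross at angle $\theta$. Each product is bounded by a slab constant from Theorem \ref{thm:slab} times a purely spatial bilinear norm.

If $d\ge3$ and $q<q_d$, the spatial norm gains a power of $D=N\theta^2$, by Lee's bilinear theorem \cite{Lee}. The slab constant loses only $D^\epsilon$, rather than $N^\epsilon$, so the sum over $\theta$ converges.

If $d=2$ and $q=14/3$, this gain is no longer available. For $\theta\le N^{-1/400}$ and normalized data, parts (a) and (b) of Theorem \ref{thm:slab} give
\[
\norm{B_\theta}_{L^2}\lesssim\theta^{-1/2},\qquad\norm{B_\theta}_{L^{3,\infty}}\lesssim(N\theta)^{2/3}.
\]
These imply the same $L^{7/3}$ bound $N^{2/7}$ for every $\theta$. However, they balance at the amplitude $N^2\theta^3$, which changes with $\theta$. After sorting the Whitney pairs by their mass, we use this to sum over $\theta$ with no loss. For $\theta>N^{-1/400}$, part (c) gains a power of $\theta$ and the sum is geometric.

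\subsection{Organization of the paper}
In \S\ref{sec:setup} we reduce to oscillatory integrals and prove the spatial estimates. Theorem \ref{thm:slab} is proved in \S\ref{sec:slab} and transferred to Whitney pairs in \S\ref{sec:pairs}. Theorem \ref{thm:main} is proved in \S\ref{sec:main}. Appendix \ref{app} treats the remaining exponents.

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$, $\theta$ and the functions being estimated, and $A\approx B$ if $A\lesssim B\lesssim A$. We may always assume that $N$ is large. We set $\langle x\rangle=1+|x|$. We fix an integrable function $\psi$ on $\R$ with $\psi(x)\ge\langle x\rangle^{-2}$ and with $\widehat\psi$ supported in $[-1,1]$, for instance a multiple of the sum of two translated Fej\'er kernels.

\section{Geometric Setup and Preliminary Lemmas}\label{sec:setup}

\subsection{Reduction to oscillatory integrals}
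For small $\omega\in\R^{d-1}$ let $\Theta(\omega)=(\sqrt{1-|\omega|^2},\omega)$.

\begin{definition}
A \emph{phase} is a real smooth function, defined on a fixed neighborhood of the origin in $\R^d\times\R^{d-1}$, such that
\begin{equation}\label{eq:phase}
\Psi(y,\omega)=y\cdot\Theta(\omega)+O(|y|^2).
\end{equation}
Our phases range over a bounded subset of $C^\infty$, and $\epsilon_0>0$ is small in terms of this set. Let $\Omega=[-\epsilon_0,\epsilon_0)^{d-1}$. An \emph{amplitude} is a sequence $(a_n)_{N\le n\le2N}$ of smooth functions supported in $\{|y|\le\epsilon_0\}\times2\Omega$, with each derivative bounded uniformly in $n$ and $N$. For $g=(g_n)_{N\le n\le 2N}$ with $\norm g^2:=\sum_n\norm{g_n}_{L^2}^2<\infty$, define
\[
T_ng_n(y):=N^{\frac{d-1}2}\int e(n\Psi(y,\omega))a_n(y,\omega)g_n(\omega)\,d\omega,
\]
\[
Ug(t,y):=\sum_ne(n^2t)T_ng_n(y),\qquad Sg(y):=\Big(\sum_n|T_ng_n(y)|^2\Big)^{1/2}.
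\]
We write $T_n'$ and $S'$ for the operators with the same phase and a second amplitude.
\end{definition}

\begin{lemma}[Reduction]\label{lem:red}
Let $2\le q<\infty$ and $s\ge0$. Suppose that
\begin{equation}\label{eq:model}
\norm{Ug}_{L^q(\T\times\R^d)}\lesssim N^s\norm g
\end{equation}
for all phases and amplitudes and all $g$ supported in $\Omega$. Then \eqref{eq:str} holds.
\end{lemma}

\begin{proof}
Normalize the period of the geodesics to be $2\pi$. By \cite{We,CdV}, the spectrum of $-\Delta$ lies within a bounded distance of $\{(k+\alpha/4)^2:k\ge0\}$ for some integer $\alpha\ge0$. Thus
\[
-\Delta=A+B,\qquad A=\sum_{n\ge1}\frac{n^2}{16}\pi_n,
\]
where the $\pi_n$ are mutually orthogonal spectral projections with sum the identity, and $B$ is bounded and commutes with them. We have $e^{it\Delta}=\sum_j\frac{(-it)^j}{j!}e^{-itA}B^j$. By this expansion, a linear change of time, and the Littlewood--Paley inequality on $M$ \cite{BGT1}, it is enough to show that
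\begin{equation}\label{eq:dyadic}
\Big\lVert\sum_{N\le n\le2N}e(n^2t)\pi_nf\Big\rVert_{L^q(\T\times M)}\lesssim N^s\norm f_{L^2}.
\end{equation}

We use Sogge's parametrix (\cite[Lemma 5.1.3]{So}; see also \cite{BGT3}). For a small fixed $\rho_0>0$ there is a Schwartz function $\chi$ with $\chi(0)=1$ such that $\chi(\sqrt{-\Delta}-\lambda)$ has kernel
\[
\lambda^{\frac{d-1}2}e^{-i\lambda\dist(y,x)}\tilde a_\lambda(y,x)+O(\lambda^{-10}).
\]
Here $\tilde a_\lambda$ is bounded in $C^\infty$ and supported where $\dist(y,x)\approx\rho_0$. On the range of $\pi_n$ we have $\sqrt{-\Delta}=n/4+O(1/n)$. Hence $\pi_nf=\chi(\sqrt{-\Delta}-n/4)f_n$ with $\norm{f_n}_{L^2}\le2\norm{\pi_nf}_{L^2}$.

By a finite partition of unity, we may restrict $y$ to a small ball about a point $y_0$, and restrict $x$ to the points $\exp_{y_0}(\rho\Theta(\omega))$ with $\rho\approx\rho_0$ and $\omega\in\Omega$, in a suitable orthonormal frame. For fixed $\rho$, the function
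\[
\Psi(y,\omega)=\frac1{8\pi}\Big[\rho-\dist\big(\exp_{y_0}(8\pi y),\exp_{y_0}(\rho\Theta(\omega))\big)\Big]
\]
satisfies \eqref{eq:phase}. Up to a negligible error, the localized sum in \eqref{eq:dyadic} is therefore an integral over $\rho$ of functions $Ug^\rho$, where $\int\norm{g^\rho}^2d\rho\lesssim\norm f_{L^2}^2$. Now apply Minkowski's inequality and \eqref{eq:model}.
\end{proof}

The $L^2$ and $L^{q_d}$ bounds of H\"ormander and Stein \cite[Theorems 2.1.1 and 2.2.1]{So} state that $\norm{T_n}_{L^2\to L^q}\lesssim N^{\sigma(q)}$ for $2\le q\le q_d$. By Minkowski's inequality,
\begin{equation}\label{eq:lin}
\norm{Sg}_{L^q}\lesssim N^{\sigma(q)}\norm g,\qquad2\le q\le q_d.
\end{equation}

\subsection{Whitney pairs}
Consider the dyadic subcubes of $\Omega$, and let $\theta_0$ be the side length that lies in $[N^{-1/2},2N^{-1/2})$. Call two cubes adjacent if their closures meet.

\begin{definition}
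Two cubes $\kappa,\kappa'$ of the same side $\theta\in[\theta_0,\epsilon_0]$ form a \emph{Whitney pair}, written $\kappa\sim\kappa'$, if their parents are adjacent, and either $\theta=\theta_0$ or $\kappa,\kappa'$ are not adjacent. We put $D=N\theta^2\in[1,N]$.
\end{definition}

The products $\kappa\times\kappa'$ partition $\Omega\times\Omega$, and each cube belongs to $O(1)$ pairs. Given a pair, let $\omega_0$ be the center of $\kappa$ and introduce the coordinates
\begin{equation}\label{eq:coord}
(x,z):=\big(\Psi(y,\omega_0),\nabla_\omega\Psi(y,\omega_0)\big)\in\R\times\R^{d-1}.
\end{equation}
By \eqref{eq:phase}, the Jacobian matrix of this change of variables is $I+O(\epsilon_0)$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Psi=x+z\cdot(\omega-\omega_0)+\sum_{i,j}(\omega-\omega_0)_i(\omega-\omega_0)_j\,r_{ij}(x,z,\omega),
\end{equation}
where the $r_{ij}$ are bounded in $C^\infty$ and $\partial_xr_{ij}=-\frac12\delta_{ij}+O(\epsilon_0)$.

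The first part of the next lemma is H\"ormander's argument \cite{Ho}, with two different frequencies.

\begin{lemma}[Bilinear estimate on surfaces]\label{lem:bil2}
Let $d=2$ and let $\kappa\sim\kappa'$ have side $\theta$. Let $g,g'$ be supported in $\kappa,\kappa'$ respectively.
\begin{enumerate}
\item[(i)] We have $\norm{Sg\,S'g'}_{L^2}\lesssim\theta^{-1/2}\norm g\norm{g'}$.
\item[(ii)] Let $h,h'$ be supported in another pair $\tilde\kappa\sim\tilde\kappa'$ of side $\theta$, where $\dist(\kappa,\tilde\kappa)\ge C_0\theta$ for a large constant $C_0$. Then
\[
|\langle Ug\,Ug',Uh\,Uh'\rangle|\lesssim N^{-10}\norm g\norm{g'}\norm h\norm{h'}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Psi_i=\Psi(\cdot,\omega_i)$, and let $A_{ij}$ be the average of $\partial_\omega\Psi(\cdot,\omega)$ over the segment from $\omega_i$ to $\omega_j$. Then $\nabla\Psi_i=(1,0)+O(\epsilon_0)$ and $\nabla A_{ij}=(0,1)+O(\epsilon_0)$.

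(i) If $\theta=\theta_0$, use \eqref{eq:lin} with $q=4$. Otherwise $\dist(\kappa,\kappa')\approx\theta$. After expanding the square functions, it suffices to bound a single product $T_ng_nT'_{n'}g'_{n'}$. Its squared $L^2$ norm is a quadratic form in $g_n\otimes g'_{n'}$. The kernel is $N^2$ times an oscillatory integral in $y$ with phase
\[
\Phi=n(\Psi_1-\Psi_3)+n'(\Psi_2-\Psi_4),\qquad\omega_1,\omega_3\in\kappa,\quad\omega_2,\omega_4\in\kappa'.
\]
We have $A_{13}-A_{24}=\delta B$, where $|\delta|\approx\theta$ and $B$ is an average of the functions $\partial_\omega^2\Psi(\cdot,\omega)$. In particular $\nabla B=(-1,0)+O(\epsilon_0)$. Hence $\Phi=\xi A_{24}+\zeta B$, where
\[
\xi=n(\omega_1-\omega_3)+n'(\omega_2-\omega_4),\qquad\zeta=n\delta(\omega_1-\omega_3).
\]
So $|\nabla\Phi|\gtrsim|\xi|+|\zeta|$, and every derivative of $\Phi$ is $O(|\xi|+|\zeta|)$. Integration by parts bounds the kernel by $CN^2\langle\xi\rangle^{-2}\langle N\theta(\omega_1-\omega_3)\rangle^{-2}$. The integral of this bound in $(\omega_3,\omega_4)$, or in $(\omega_1,\omega_2)$, is $O(\theta^{-1})$. Schur's test gives (i).

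(ii) Expanding the inner product produces the phases
\[
n_1\Psi_1+n_2\Psi_2-n_3\Psi_3-n_4\Psi_4=\xi\Psi_1+\zeta A_{13}+O_{C^\infty}(N\theta),
\]
where now $\xi=n_1+n_2-n_3-n_4$ and $\zeta=(n_3+n_4)(\omega_1-\omega_3)$, with $\omega_1\in\kappa$ and $\omega_3\in\tilde\kappa$. Since $|\zeta|\ge C_0N\theta$, the gradient has size $\approx|\xi|+|\zeta|\ge N^{1/2}$ and controls all higher derivatives. Repeated integration by parts gives (ii).
\end{proof}

In higher dimensions we use the following case of Lee's theorem \cite[Theorem 1.1]{Lee}, rescaled as in the work of Blair and Sogge \cite{BS}.

\begin{theorem}[Lee]\label{thm:lee}
Let a real function $\phi(x,w,\xi)$ and cutoffs $\chi_1,\chi_2$ range over bounded subsets of $C^\infty$ on a fixed ball in $\R\times\R^{d-1}\times\R^{d-1}$. Suppose that the $\xi$-supports of $\chi_1$ and $\chi_2$ are $\frac12$-separated. Suppose also that, near the supports, $\nabla_{x,w}\phi-(-|\xi|^2/2,\xi)$ and its $\xi$-derivatives of order at most two are sufficiently small. Then, for $r=(d+2)/d$, $c_1,c_2\in[1,2]$ and $D\ge1$,
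\[
\Big\lVert\prod_{i=1}^2\int e(Dc_i\phi)\chi_ih_i(\xi)\,d\xi\Big\rVert_{L^r_{x,w}}\lesssim_\epsilon D^{-\frac dr+\epsilon}\norm{h_1}_{L^2}\norm{h_2}_{L^2}.
\]
\end{theorem}

Since $r<2$, this does not pass to square functions by Minkowski's inequality. The next proof shows that a smaller power gain does.

\begin{lemma}[Bilinear estimate in higher dimensions]\label{lem:bild}
Let $d\ge3$ and $2<q<q_d$. There is $c=c(d,q)>0$ such that, whenever $g,g'$ are supported in a pair $\kappa\sim\kappa'$ of side $\theta$,
\[
\norm{Sg\,S'g'}_{L^{q/2}}\lesssim N^{2\sigma(q)}D^{-c}\norm g\norm{g'}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lin} we may assume that $\theta>\theta_0$. Let $\norm g=\norm{g'}=1$ and $d\nu=N^{\frac{d-1}2}dy$. Discarding the $n$ with $g_n=0$, put
\[
v_n=N^{-\frac{d-1}4}\frac{T_ng_n}{\norm{g_n}_{L^2}},\qquad\Sigma=N^{-\frac{d-1}4}Sg,
\]
and define $v_n'$ and $\Sigma'$ in the same way. Then $\Sigma^2$ is a convex combination of the $|v_n|^2$. By \eqref{eq:lin}, all these functions are $O(1)$ in $L^p(\nu)$ for $2\le p\le q_d$. We must show that $\norm{\Sigma\Sigma'}_{L^{q/2}(\nu)}\lesssim D^{-c}$. For $j\in\Z^{d-1}$, let $Y_j$ be the tube on which $z\in\theta(j+[0,1)^{d-1})$.

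\emph{Step 1: summation over tubes.} We claim that
\begin{equation}\label{eq:tubes}
\sum_j\norm\Sigma_{L^q(Y_j,\nu)}^2+\sum_j\norm{\Sigma'}_{L^q(Y_j,\nu)}^2\lesssim1.
\end{equation}
Let $\chi$ be a bump function adapted to $2\kappa$ and equal to $1$ on $\kappa$. The operator $T_n\chi^2T_n^*$ maps $L^{q'}(dy)$ to $L^q(dy)$ with norm $O(N^{2\sigma(q)})$. If $|j-j'|$ exceeds a large constant, then \eqref{eq:taylor} and integration by parts in $(\omega-\omega_0)/\theta$ bound its kernel on $Y_j\times Y_{j'}$ by $C_A(N\theta)^{d-1}(D|j-j'|)^{-A}$, for any $A$. Moreover $|Y_j|\lesssim\theta^{d-1}$, and
\[
(N\theta)^{d-1}\theta^{2(d-1)/q}=N^{2\sigma(q)}D^{(d-1)(\frac12+\frac1q)}.
\]
So the norm from $L^{q'}(Y_{j'})$ to $L^q(Y_j)$ is always $O(N^{2\sigma(q)}\langle j-j'\rangle^{-d})$. Schur's test and the $TT^*$ argument give $\sum_j\norm{v_n}^2_{L^q(Y_j,\nu)}\lesssim1$. The same holds for $v_n'$, and \eqref{eq:tubes} follows from the triangle inequality in $L^{q/2}$.

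\emph{Step 2: a single product on a tube.} Substitute $z=\theta(j+w)$ and $\omega=\omega_0+\theta\xi$ in \eqref{eq:taylor}. This gives
\[
n\Psi=nx+n\theta^2j\cdot\xi+D\frac nN\phi,\qquad\phi=w\cdot\xi+\sum_{i,k}\xi_i\xi_k\,r_{ik}\big(x,\theta(j+w),\omega_0+\theta\xi\big).
\]
The first two terms only produce unimodular factors, and $\phi$ satisfies the hypotheses of Theorem \ref{thm:lee} because $\theta\le\epsilon_0$. Therefore
\begin{equation}\label{eq:scalar}
\norm{v_nv'_{n'}}_{L^r(Y_j,\nu)}\lesssim_\epsilon D^{\frac{d-1}2(1+\frac1r)-\frac dr+\epsilon}=D^{-\frac1{d+2}+\epsilon}.
\end{equation}

\emph{Step 3: square functions on a tube.} Let $0<\delta<1$, $\gamma=1-2/q_d$ and $E=Y_j\cap\{\Sigma\ge\delta,\ \Sigma'\ge\delta\}$. By convexity, $\int_E|v_n|^2d\nu\ge\delta^2\nu(E)$ for some $n$. For $E'=E\cap\{|v_n|\ge\delta/2\}$, H\"older's inequality gives
\[
\delta^2\nu(E)\lesssim\int_{E'}|v_n|^2d\nu\lesssim\nu(E')^\gamma.
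\]
In the same way, there is an $n'$ for which $E''=E'\cap\{|v'_{n'}|\ge\delta/2\}$ satisfies $\delta^2\nu(E')\lesssim\nu(E'')^\gamma$. By \eqref{eq:scalar}, $\nu(E'')\lesssim(\delta^{-2}D^{-1/(d+3)})^r$. Hence $\nu(E)\lesssim\delta^{-C}D^{-c_1}$, with $C,c_1>0$ depending only on $d$.

On $E$ we use the $L^{q_d}$ bounds. Off $E$ one of the two factors is less than $\delta$, and we use its $L^2$ bound. This yields
\[
\norm{\Sigma\Sigma'}_{L^{q/2}(Y_j,\nu)}\lesssim\nu(E)^{\frac2q-\frac2{q_d}}+\delta^{1-\frac2q}\lesssim D^{-c_2}
\]
for some $c_2>0$, if $\delta$ is a small negative power of $D$. Finally, by \eqref{eq:tubes},
\[
\int(\Sigma\Sigma')^{q/2}d\nu\lesssim D^{-c_2(\frac q2-1)}\sum_j\norm\Sigma_{L^q(Y_j,\nu)}\norm{\Sigma'}_{L^q(Y_j,\nu)}\lesssim D^{-c_2(\frac q2-1)}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:slab}}\label{sec:slab}
Part (a) follows by restricting \eqref{eq:weak} to the slab. For the other two parts we will use the divisor bound in the form
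\begin{equation}\label{eq:div}
\Big\lVert\sum_{1\le n\le2N}b_ne(n^2t)\Big\rVert_{L^4(\T)}\lesssim_\epsilon N^\epsilon\norm b_{\ell^2}.
\end{equation}

\subsection{The fourth moment}
Let $\mathcal N$ be the set of $\mathbf n\in([N,2N]\cap\Z)^4$ such that $n_1^2+n_2^2=n_3^2+n_4^2$ and $n_1\notin\{n_3,n_4\}$. Put $\xi(\mathbf n)=n_1+n_2-n_3-n_4$ and $b_{\mathbf n}=\prod_i|b_{n_i}|$.

\begin{lemma}[Weighted count]\label{lem:count}
Suppose that $b$ is supported in a subinterval of $[N,2N]$ of length $N/16$. Then $0<|\xi(\mathbf n)|\le N/8$ for every $\mathbf n\in\mathcal N$ with $b_{\mathbf n}\neq0$, and
\[
\sum_{\mathbf n\in\mathcal N}b_{\mathbf n}\log\frac N{8|\xi(\mathbf n)|}\le2\log(4N^2)\norm b_{\ell^2}^4.
\]
\end{lemma}

\begin{proof}
For a nonzero rational $r=j/k$ in lowest terms, let
\[
H(r)=\log|jk|=\sum_p|v_p(r)|\log p,
\]
where $v_p$ is the $p$-adic valuation. The kernel
\[
\tfrac12(|x+x'|-|x-x'|)=\sgn(x)\sgn(x')\min(|x|,|x'|)
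\]
is positive semidefinite on $\R$. Summing over $p$, we see that
\[
\Gamma(r,r'):=\tfrac12\big(H(rr')-H(r/r')\big)
\]
is positive semidefinite on the nonzero rationals. Also $\Gamma(r,r)=H(r)$.

For $n\ne n'$ put $\rho(n,n')=\frac{n-n'}{n+n'}$, so that $H(\rho(n,n'))\le\log(4N^2)$. An element of $\mathcal N$ is the same thing as two distinct pairs $(n_1,n_3)$ and $(n_4,n_2)$ with $n_1^2-n_3^2=n_4^2-n_2^2\ne0$. Set $\Gamma(\mathbf n)=\Gamma(\rho(n_1,n_3),\rho(n_4,n_2))$. We apply positivity to the pairs with a given nonzero value of $n^2-n'^2$, with weights $|b_nb_{n'}|$, and then sum over that value. Separating the diagonal terms, we obtain
\begin{equation}\label{eq:pos}
-\sum_{\mathbf n\in\mathcal N}b_{\mathbf n}\Gamma(\mathbf n)\le\log(4N^2)\norm b_{\ell^2}^4.
\end{equation}

For $\mathbf n\in\mathcal N$ define
\[
\alpha=\frac{n_1-n_3}{n_2+n_4}=\frac{n_4-n_2}{n_1+n_3},\qquad\beta=\frac{n_1-n_3}{n_4-n_2}=\frac{n_2+n_4}{n_1+n_3}.
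\]
The product and the quotient of $\rho(n_1,n_3)$ and $\rho(n_4,n_2)$ are $\alpha^2$ and $\beta^2$. Hence $\Gamma(\mathbf n)=H(\alpha)-H(\beta)$.

Now let $\tilde{\mathbf n}=(n_1,n_2,n_4,n_3)\in\mathcal N$, and write $r^*=\frac{1-r}{1+r}$. Taking mediants of equal fractions, we find that the parameters of $\tilde{\mathbf n}$ are
\[
\tilde\alpha=\frac{n_1-n_4}{n_2+n_3}=\frac{n_3-n_2}{n_1+n_4}=\beta^*,\qquad
\tilde\beta=\frac{n_1-n_4}{n_3-n_2}=\frac{n_2+n_3}{n_1+n_4}=\alpha^*.
\]
In particular $\beta\ne1$. Note also that $0<|\alpha|\le\frac12$, that $\beta\ge\frac12$, and that
\[
|\xi(\mathbf n)|=(n_1+n_3)|\alpha||1-\beta|\ge2N|\alpha||1-\beta|>0.
\]
If $r=j/k\notin\{0,\pm1\}$ is in lowest terms, then $\gcd(k-j,k+j)\in\{1,2\}$. Thus $H(r)-H(r^*)-\log\frac{|r|}{|1-r^2|}$ equals $0$ or $\log4$. It follows that
\begin{align*}
\Gamma(\mathbf n)+\Gamma(\tilde{\mathbf n})&=\big[H(\alpha)-H(\alpha^*)\big]-\big[H(\beta)-H(\beta^*)\big]\\
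&\le\log\frac{4|\alpha||1-\beta|(1+\beta)}{(1-\alpha^2)\beta}\le\log\frac{8|\xi(\mathbf n)|}N.
\end{align*}
The involution $\mathbf n\mapsto\tilde{\mathbf n}$ preserves $b_{\mathbf n}$, so \eqref{eq:pos} gives the stated inequality. The bound $|\xi(\mathbf n)|\le N/8$ follows from the support condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slab}(b)]
By the triangle inequality we may assume that $b$ is supported as in Lemma \ref{lem:count}. We may also take $J=[0,1/D]$. Majorizing $1_J(x)$ by $4\psi(Dx)$ and expanding, we get
\[
D\int_{J\times\T}|\E b|^4\,dx\,dt\lesssim\norm b_{\ell^2}^4+\sum_{\mathbf n\in\mathcal N,\ |\xi(\mathbf n)|\le D}b_{\mathbf n}.
\]
All weights in Lemma \ref{lem:count} are nonnegative. If $D\le N^{1-\eta}$ and $N$ is large, those with $|\xi(\mathbf n)|\le D$ are at least $\frac\eta2\log N$. This proves $K_4\lesssim_\eta1$. The bound $K_4\lesssim_\epsilon D^\epsilon$ follows from this when $D\le N^{1/2}$, and from \eqref{eq:div} when $D>N^{1/2}$.
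\end{proof}

\subsection{Large angles}
The next lemma is Bourgain's large values argument \cite{Bo89}, carried out on a short interval.

\begin{lemma}[Short intervals]\label{lem:short}
Let $I\subset[N,2N]$ be an interval of length $\ell\gtrsim N^{1-1/400}$. If $F(t)=\sum_{n\in I}b_ne(n^2t)$ and $\norm b_{\ell^2}=1$, then
\[
\int_\T|F|^{14/3}\lesssim\ell^{4/3}/N.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:div}, the set where $|F|^2\le N^{-1/100}\ell$ contributes $O(\ell^{1/3}N^{-1/300+\epsilon})$, which is acceptable. Let $L=N\ell$. Since $|F|^2\le2\ell$ and $\frac{16}7<\frac73$, it suffices to prove that
\begin{equation}\label{eq:large}
|\{|F|^2\ge\delta\ell\}|\lesssim_\epsilon\delta^{-\frac{16}7-\epsilon}L^{-1},\qquad N^{-1/100}\le\delta\le2.
\end{equation}
Let $t_1,\dots,t_R$ be a maximal $1/L$-separated subset of this superlevel set. The measure of the set is then at most $2R/L$. Let $\chi\ge1_I$ be a nonnegative bump function adapted to $2I\subset[N/2,3N]$, and let $W(t)=\sum_n\chi(n)e(n^2t)$. By Cauchy--Schwarz,
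\begin{equation}\label{eq:halasz}
R^2\delta\ell\le\sum_{r,r'}|W(t_r-t_{r'})|.
\end{equation}

Write $t=j/k+\tau$ with $\gcd(j,k)=1$, $k\le12N$ and $|\tau|\le1/(12kN)$. Poisson summation and the bound $\sqrt{2k}$ for Gauss sums give
\[
|W(t)|\lesssim k^{-1/2}\sum_{h\in\Z}\Big|\int\chi(y)e(\tau y^2-hy/k)\,dy\Big|.
\]
On the support of $\chi$ we have $|2\tau y|\le1/(2k)$. Integration by parts therefore bounds the integral by $C\ell\langle\ell h/k\rangle^{-2}$ if $h\ne0$, and by $C\ell\langle L\tau\rangle^{-2}$ if $h=0$. Hence
\[
|W(t)|\lesssim\ell k^{-1/2}\langle L\tau\rangle^{-2}+N^{1/2}.
\]
Let $Q=C\delta^{-2}$ with $C$ large. The error $N^{1/2}$ and the terms with $k>Q$ can be absorbed into the left side of \eqref{eq:halasz}. Another application of Cauchy--Schwarz, followed by Poisson summation, gives
\begin{align*}
R^2\delta^2&\lesssim\sum_{r,r'}\sum_{k\le Q}\frac1k\sum_{j\in\Z}\psi\big(L(t_r-t_{r'}-j/k)\big)\\
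&\lesssim\frac1L\sum_{|h|\le L}d_Q(h)|Z(h)|^2,
\end{align*}
where $Z(h)=\sum_re(ht_r)$ and $d_Q(h)=\#\{k\le Q:k\mid h\}$. Since $Q^8\le L$, the divisor bound gives
\[
\frac1L\sum_{|h|\le L}d_Q(h)^8\lesssim\sum_{k_1,\dots,k_8\le Q}\frac1{\operatorname{lcm}(k_1,\dots,k_8)}\lesssim_\epsilon Q^\epsilon.
\]
The large sieve inequality gives $\sum_{|h|\le L}|Z(h)|^2\lesssim LR$. As $|Z|\le R$, it follows that $\sum_{|h|\le L}|Z(h)|^{16/7}\lesssim LR^{9/7}$. By H\"older's inequality, $R^2\delta^2\lesssim_\epsilon Q^\epsilon R^{9/8}$, which proves \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slab}(c)]
Let $p=14/3$, and split $[N,2N]$ into equal intervals $I$ of length $\ell\approx\theta N$. In the variables $(Nx,N^2t)$, the functions $\E(1_Ib)$ have frequencies in arcs of length $\approx\theta$ on a fixed parabola. In the same variables the slab is a column of squares of side $\theta^{-2}$. The $\ell^2$ decoupling theorem \cite{BD} holds on each such square, with constant $C_\epsilon\theta^{-\epsilon}$ and a rapidly decaying weight on the right side. Summing over the squares by Minkowski's inequality, we obtain
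\[
\norm{\E b}_{L^p(J\times\T)}\lesssim_\epsilon\theta^{-\epsilon}\Big(\sum_I\sup_x\norm{\E(1_Ib)(x,\cdot)}_{L^p(\T)}^2\Big)^{1/2}.
\]
Lemma \ref{lem:short} now gives $K_p^p\lesssim_\epsilon\theta^{4/3-p\epsilon}N^{1/3}$. Take $p\epsilon=1/3$.
\end{proof}

\section{Strichartz Estimates for Whitney Pairs}\label{sec:pairs}
From now on $g$ is supported in $\Omega$ and $\norm g=1$. Define a probability measure $m$ on $\Omega$ by $m(E)=\norm{1_Eg}^2$, and put $u_\kappa=U(1_\kappa g)$. Norms of products $u_\kappa u_{\kappa'}$ are taken on $\T\times\R^d$ with Lebesgue measure.

\begin{proposition}\label{prop:pairs}
Let $\kappa\sim\kappa'$ have side $\theta$, and let $w=(m(\kappa)m(\kappa'))^{1/2}$. If $d=2$, then
\begin{align}
\norm{u_\kappa u_{\kappa'}}_{L^{3,\infty}}&\lesssim(N\theta)^{2/3}w,\label{eq:p3}\\
\norm{u_\kappa u_{\kappa'}}_{L^2}&\lesssim\theta^{-1/2}w&&\text{if }\theta\le N^{-1/400},\label{eq:p2}\\
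\norm{u_\kappa u_{\kappa'}}_{L^{7/3}}&\lesssim\theta^{1/7}N^{2/7}w&&\text{if }\theta>N^{-1/400}.\label{eq:p73}
\end{align}
If $d\ge3$ and $2<q<q_d$, then for some $c=c(d,q)>0$,
\begin{equation}\label{eq:pd}
\norm{u_\kappa u_{\kappa'}}_{L^{q/2}}\lesssim D^{-c}N^{2\sigma(q)}w.
\end{equation}
\end{proposition}

\begin{proof}
We use the coordinates \eqref{eq:coord}. Write $T_n(1_\kappa g_n)=e(nx)V_n(x,z)$ and $V=(V_n)$, so that
\[
u_\kappa(t,x,z)=\E[V(x,z)](x,t).
\]
Put $G=\norm V_{\ell^2}+D^{-1}\norm{\partial_xV}_{\ell^2}$. Define $V'$ and $G'$ in the same way from $\kappa'$, using the same coordinates. By \eqref{eq:taylor}, applying $D^{-1}\partial_x$ to $V_n$ replaces $a_n$ by
\[
D^{-1}\partial_xa_n+2\pi i\sum_{j,k}\frac{(\omega-\omega_0)_j(\omega-\omega_0)_k}{\theta^2}\cdot\frac nN(\partial_xr_{jk})a_n.
\]
The quotients by $\theta^2$ are bounded on $\kappa\cup\kappa'$ and can be absorbed into $g$. The remaining factors are amplitudes. Thus $G$ is at most a sum of $O(1)$ square functions $Sh$, with various amplitudes, where $h$ is supported in $\kappa$ and $\norm h\lesssim m(\kappa)^{1/2}$. The same holds for $G'$ with $\kappa'$. If $d=2$, then \eqref{eq:lin} and Lemma \ref{lem:bil2} give
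\begin{equation}\label{eq:G2}
\norm{GG'}_{L^3}\lesssim N^{1/3}w,\qquad\norm{GG'}_{L^2}\lesssim\theta^{-1/2}w.
\end{equation}
If $d\ge3$ and $2<q<q_d$, then Lemma \ref{lem:bild} gives
\begin{equation}\label{eq:Gd}
\norm{GG'}_{L^{q/2}}\lesssim D^{-c}N^{2\sigma(q)}w.
\end{equation}

Next we freeze the coefficients on slabs. Partition the $x$-axis into intervals $J$ of length $1/D$. For $x\in J$, apply the inequality $|\varphi(x)|\le\int_J(D|\varphi|+|\varphi'|)$ to
\[
\varphi(\tilde x)=\E[V(\tilde x,z)](x,t)\cdot\E[V'(\tilde x,z)](x,t).
\]
Now take the norm in $(x,t)$ on the slab, with its probability measure. For $q\ge2$, the inequalities of Minkowski and H\"older give
\[
\norm{u_\kappa u_{\kappa'}(\cdot,\cdot,z)}_{L^{q/2}(J\times\T)}\lesssim K_q^2\,D\int_J(GG')(\tilde x,z)\,d\tilde x.
\]
We raise this to the power $q/2$, use Jensen's inequality, sum over $J$ and integrate in $z$. The result is
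\begin{equation}\label{eq:transfer}
\norm{u_\kappa u_{\kappa'}}_{L^{q/2}}\lesssim K_q^2\norm{GG'}_{L^{q/2}}.
\end{equation}
The space $L^{3,\infty}$ is normable and contains products of two $L^{6,\infty}$ functions. The same argument, with the measures of superlevel sets summed over $J$ and $z$, therefore gives
\[
\norm{u_\kappa u_{\kappa'}}_{L^{3,\infty}}\lesssim K_{6,\infty}^2\norm{GG'}_{L^3}\lesssim D^{1/3}N^{1/3}w.
\]
This is \eqref{eq:p3}. The estimate \eqref{eq:p2} follows from \eqref{eq:transfer}, \eqref{eq:G2} and Theorem \ref{thm:slab}(b). For \eqref{eq:p73}, Theorem \ref{thm:slab}(c) and H\"older's inequality give
\[
\norm{u_\kappa u_{\kappa'}}_{L^{7/3}}^{7/3}\lesssim\theta N^{1/3}\norm{GG'}_{L^2}^{4/3}\norm{GG'}_{L^3}\lesssim\theta^{1/3}N^{2/3}w^{7/3}.
\]
Finally, if $d\ge3$ then $q<q_d\le4$, so $K_q\le K_4\lesssim_\epsilon D^\epsilon$. Thus \eqref{eq:pd} follows from \eqref{eq:transfer} and \eqref{eq:Gd}, with a smaller $c$.
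\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
By Lemma \ref{lem:red}, it suffices to prove \eqref{eq:model} with $s=\mu(q)$. The case $q=2$ follows from \eqref{eq:lin} and Plancherel's theorem. For $q>2$ we start from the identity
\[
(Ug)^2=\sum_\theta\sum_{(\kappa,\kappa')\in\mathcal W_\theta}u_\kappa u_{\kappa'},
\]
where $\mathcal W_\theta$ is the set of Whitney pairs of side $\theta$. By Cauchy--Schwarz, for each $\theta$,
\begin{equation}\label{eq:cs}
\sum_{(\kappa,\kappa')\in\mathcal W_\theta}(m(\kappa)m(\kappa'))^{1/2}\lesssim1.
\end{equation}

\subsection{Dimension at least three}
Let $2<q<q_d$, so that $\mu(q)=\sigma(q)$. By \eqref{eq:pd} and \eqref{eq:cs},
\[
\norm{Ug}_{L^q}^2\lesssim N^{2\sigma(q)}\sum_{\theta\ge\theta_0}(N\theta^2)^{-c}\lesssim N^{2\sigma(q)}.
\]
This proves Theorem \ref{thm:main}(ii).

\subsection{Small angles on surfaces}
Let $d=2$. If $\kappa\sim\kappa'$, then $\kappa'$ lies in the concentric dilate $7\kappa$. For $k\ge0$, let $\mathcal W_{\theta,k}$ consist of the pairs in $\mathcal W_\theta$ with $2^{-k-1}<m(7\kappa)\le2^{-k}$. Pairs with $m(7\kappa)=0$ contribute nothing. Define
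\[
B_{\theta,k}=\sum_{\mathcal W_{\theta,k}}u_\kappa u_{\kappa'},\qquad
\beta_{\theta,k}=\Big(\sum_{\mathcal W_{\theta,k}}m(\kappa)m(\kappa')\Big)^{1/2}.
\]

\begin{lemma}\label{lem:class}
We have $\sum_\theta\beta_{\theta,k}^2\le2^{1-k}$. Moreover, if $\theta\le N^{-1/400}$, then
\[
\norm{B_{\theta,k}}_{L^2}\lesssim\theta^{-1/2}\beta_{\theta,k},\qquad
\norm{B_{\theta,k}}_{L^{3,\infty}}\lesssim2^{k/2}(N\theta)^{2/3}\beta_{\theta,k}.
\]
\end{lemma}

\begin{proof}
The sets $\kappa\times\kappa'$ are pairwise disjoint, also across different scales. If $(\omega,\omega')$ lies in one coming from some $\mathcal W_{\theta,k}$, then the segment between $\omega$ and $\omega'$ has $m$-measure at most $2^{-k}$. For fixed $\omega$, the set of such $\omega'$ has $m$-measure at most $2^{1-k}$. Integrating in $dm(\omega)$ proves the first claim.

For the $L^2$ bound, expand the square. Each pair has $O(1)$ pairs within distance $C_0\theta$, and these terms are controlled by \eqref{eq:p2}. There are $O(N^{1/2})$ pairs in all, so by Lemma \ref{lem:bil2}(ii) the other terms contribute $O(N^{-9}\beta_{\theta,k}^2)$.

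For fixed $\theta$ the intervals $7\kappa$ have bounded overlap, so $\#\mathcal W_{\theta,k}\lesssim2^k$. The $L^{3,\infty}$ bound now follows from \eqref{eq:p3}, the normability of $L^{3,\infty}$, and Cauchy--Schwarz.
\end{proof}

\begin{proposition}[Summing the scales]\label{prop:sum}
The function $B_k=\sum_{\theta\le N^{-1/400}}B_{\theta,k}$ satisfies $\norm{B_k}_{L^{7/3}}\lesssim2^{-2k/7}N^{2/7}$.
\end{proposition}

\begin{proof}
For $\tau\in\theta_02^{\Z}$, put
\[
\gamma_\tau=\sum_\theta\min\Big(\frac\theta\tau,\frac\tau\theta\Big)^{1/2}\beta_{\theta,k},\qquad\lambda_\tau=2^kN^2\tau^3.
\]
By Young's inequality and Lemma \ref{lem:class}, $\sum_\tau\gamma_\tau^2\lesssim2^{-k}$. In particular $\gamma_\tau\lesssim2^{-k/2}$.

The part of $B_k$ with $\theta\ge\tau$ has $L^2$ norm $O(\tau^{-1/2}\gamma_\tau)$. The part with $\theta<\tau$ has $L^{3,\infty}$ norm $O(2^{k/2}(N\tau)^{2/3}\gamma_\tau)$. Therefore
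\[
|\{|B_k|>\lambda_\tau\}|\lesssim\frac{\gamma_\tau^2}{\tau\lambda_\tau^2}+\frac{2^{3k/2}N^2\tau^2\gamma_\tau^3}{\lambda_\tau^3}\lesssim\frac{\gamma_\tau^2}{\tau\lambda_\tau^2}.
\]
The levels $\lambda_\tau$ form a two-sided geometric sequence with ratio $8$. Hence
\[
\int|B_k|^{7/3}\lesssim\sum_\tau\lambda_\tau^{7/3}|\{|B_k|>\lambda_\tau\}|\lesssim2^{k/3}N^{2/3}\sum_\tau\gamma_\tau^2\lesssim2^{-2k/3}N^{2/3}.\qedhere
\]
\end{proof}

\subsection{Conclusion on surfaces}
We use Proposition \ref{prop:sum} for the small angles, and \eqref{eq:p73} with \eqref{eq:cs} for the large ones. This gives
\[
\norm{Ug}_{L^{14/3}}^2\lesssim N^{2/7}\Big(\sum_{k\ge0}2^{-2k/7}+\sum_{\theta\le\epsilon_0}\theta^{1/7}\Big)\lesssim N^{2/7}.
\]
We also have $\norm{Ug}_{L^2}\lesssim1$ and, by Cauchy--Schwarz, $\norm{Ug}_{L^\infty}\lesssim N$. Interpolation yields \eqref{eq:model} with
\[
s=\frac14-\frac1{2q}\quad\text{for }2\le q\le\frac{14}3,\qquad s=1-\frac4q\quad\text{for }\frac{14}3\le q<\infty.
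\]
In both ranges $s=\mu(q)$. This proves Theorem \ref{thm:main}(i).\qed

\appendix
\section{The Remaining Exponents and Rudin's Conjecture}\label{app}
A set of integers is a $\Lambda(q)$ set if $\norm F_{L^q(\T)}\lesssim\norm F_{L^2(\T)}$ for all trigonometric polynomials $F$ with frequencies in the set. The squares do not form a $\Lambda(4)$ set. Rudin's conjecture is that they form a $\Lambda(q)$ set for every $q<4$. The following observation extends the treatment of $q=4$ in \cite{BGT1}.

\begin{proposition}
Let $d\ge3$ and $q_d\le q\le4$. If the squares form a $\Lambda(q)$ set, then \eqref{eq:str} holds with $s=\mu(q)$ on every $d$-dimensional Zoll manifold. Conversely, if it holds on $S^d$, then the squares form a $\Lambda(q)$ set.
\end{proposition}

\begin{proof}
In this range $\mu(q)=\frac{d-1}2-\frac dq$. For the first claim, apply the $\Lambda(q)$ inequality in $t$ at each point of $M$. Minkowski's inequality and Sogge's bound $\norm{\pi_n}_{L^2\to L^q}\lesssim n^{\mu(q)}$ \cite{So} then give \eqref{eq:dyadic}.

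For the converse, let $Z_k$ be the zonal harmonic of degree $k$ that equals $1$ at its pole $y_0$, so that $\norm{Z_k}_{L^2}\approx k^{-(d-1)/2}$. Take $f=\sum_{N\le k<2N}b_kZ_k$. Bernstein's inequality gives $|e^{it\Delta}f(y_0)|\lesssim N^{d/q}\norm{e^{it\Delta}f}_{L^q(S^d)}$. Hence \eqref{eq:str} implies
\[
\Big\lVert\sum_{N\le k<2N}b_ke^{-itk(k+d-1)}\Big\rVert_{L^q(0,2\pi)}\lesssim N^{\frac dq+\mu(q)-\frac{d-1}2}\norm b_{\ell^2}=\norm b_{\ell^2}.
\]
By the Littlewood--Paley inequality, $\{k(k+d-1)\}$ is a $\Lambda(q)$ set. So is its affine image $\{(2k+d-1)^2\}$. If $d$ is odd, dividing by $4$ finishes the proof.

If $d$ is even, we have shown that the odd squares form a $\Lambda(q)$ set. Given $F$ with nonzero square frequencies, let $F_j$ be the part whose frequencies are $4^j$ times an odd square. The $F_j$ are martingale differences for the averages over the translations by $4^{-j}\Z$. Burkholder's inequality then gives
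\[
\norm F_{L^q}^2\lesssim\sum_j\norm{F_j}_{L^q}^2\lesssim\sum_j\norm{F_j}_{L^2}^2=\norm F_{L^2}^2.\qedhere
\]
\end{proof}

\end{document}
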